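\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,fullpage}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem*{thm3}{Theorem 3}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Ical}{\mathcal I}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Ucal}{\mathcal U}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\Xcal}{\mathcal X}
\newcommand{\Ycal}{\mathcal Y}
\newcommand{\nfr}{\mathfrak n}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
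\newcommand{\PP}{\mathbb P}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Igs}{\mathrm{Igs}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Ha}{\mathsf{Ha}}
\newcommand{\zip}{\mathsf{zip}}
\newcommand{\GZip}{G\text{-}\mathtt{Zip}}
\newcommand{\GF}{G\text{-}\mathtt{ZipFlag}}

\begin{document}

\title{The cone conjecture for strata of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Koskivirta showed that the weights of Siegel automorphic forms in characteristic $p$ are determined, up to multiples, by the stack of $G$-zips. We extend this theorem to all flag strata, to the normalized closures of all Ekedahl--Oort strata, Newton strata and central leaves, and in fact to every normal scheme over the Shimura variety that is defined in terms of the $p^m$-torsion. In this generality, $G$-zips must be replaced by truncated Barsotti--Tate groups of a bounded level. The result holds for Hodge-type Shimura varieties at any prime of good reduction, provided that the minimal compactification has no boundary divisor. As an application, we obtain the optimal bound for the order of vanishing of a Siegel modular form along a central leaf.
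\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the existence of sections of line bundles on Shimura varieties in characteristic $p$ and on their strata. Let $S$ be the special fiber, over $k=\overline{\FF}_p$, of a Hodge-type Shimura variety with good reduction. It has a smooth surjection onto the stack $\GZip^\mu$, and the automorphic vector bundles $\Vcal_I(\lambda)$ are pulled back from this stack. Let $\Ccal(\overline{\FF}_p)$ be the set of $\lambda$ such that $\Vcal_I(N\lambda)$ has a nonzero section on $S$ for some $N\geq 1$. Define $\Ccal_{\zip}$ in the same way on $\GZip^\mu$. The Cone Conjecture of Goldring--Koskivirta \cite{GK18} predicts that
\begin{equation}\label{eq-cone}\tag{1}
\Ccal(\overline{\FF}_p)=\Ccal_{\zip}.
\end{equation}
For Hilbert modular varieties this is due to Goldring--Koskivirta \cite{GK18} and Diamond--Kassaei \cite{DK17}. Several groups of small rank were treated in \cite{GK22}. Koskivirta \cite{Kos24} then proved \eqref{eq-cone} for the Siegel varieties $\overline{\Acal}_{n,\mathsf K}$.

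As pointed out in \cite{Kos24}, the method used there says nothing about the smaller strata of $S$ or of its flag space. Moreover, the literal analogue of \eqref{eq-cone} for strata is false. On some Goren--Oort strata of Hilbert modular varieties, the cone of weights is strictly larger than the cone spanned by the Hasse invariants, which is the zip cone of the stratum (see \cite{GK18,Kos23}, and \cite{DK25} for the exact cones). One is thus left with the question of whether the cone of a stratum is a local invariant at $p$ at all.

We show that it always is. Let $\Xcal_m$ be the stack over $k$ of $m$-truncated Barsotti--Tate groups with $G$-structure of type $\mu$. In the Siegel case it classifies principally polarized truncated Barsotti--Tate groups, and the map $S\to\Xcal_m$ sends $A$ to $A[p^m]$. For a stack $\Ycal$ which is schematic and of finite type over $\Xcal_m$, put
\[
Y=\Ycal\times_{\Xcal_m}S,\qquad \Ycal_r=\Ycal\times_{\Xcal_m}\Xcal_r\quad(r\geq m).
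\]
Our main result is the following.

\begin{thm1}
Assume that the boundary of the minimal compactification is empty or has codimension at least two; for instance, $S=\overline{\Acal}_{n,\mathsf K}$ with $n\geq 2$. For each $m\geq1$ there is an integer $m'\geq m$, depending only on $(G,\mu,m)$, with the following property. If $\Ycal$ is normal and $\Lcal$ is a line bundle on $\Ycal$, then
\[
H^0(Y,\Lcal^N)\neq 0\text{ for some }N\geq1
\iff
H^0(\Ycal_{m'},\Lcal^N)\neq 0\text{ for some }N\geq 1 .
\]
\end{thm1}

There is no restriction on $p$. The theorem applies to every closed flag stratum and to the normalized closures of Ekedahl--Oort strata, Newton strata and central leaves. In particular, their cones of weights depend only on the local datum $(G,\mu)$. It also applies to normalized blow-ups along such strata, and to the normalized components of the special fiber of a Siegel variety with Iwahori level. When $\Ycal$ comes from $\GZip^\mu$ and is generically $\mu$-ordinary, the section already exists over $\GZip^\mu$. Equality \eqref{eq-cone} is the special case where $Y$ is the whole flag space.

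The Hilbert examples show that one cannot always take $m'=m$. The assumption on the boundary cannot be dropped either, since $\omega^{-1}$ has sections on the open modular curve. For non-normal $\Ycal$ we only obtain a statement on the normalization. We do not address the version of the Cone Conjecture for abstract schemes over $\GZip^\mu$.

The proof also keeps track of vanishing conditions, which gives explicit results such as the next one.

\begin{thm2}
Let $n\geq2$ and let $f\in H^0(\overline{\Acal}_{n,\mathsf K},\omega^\kappa)$ be nonzero. Every central leaf with $a$-number $a$ contains a point $x$ such that
\[
\operatorname{ord}_x(f)\leq \frac{a\kappa}{p-1}.
\]
In particular, $f$ has order at most $n\kappa/(p-1)$ at some superspecial point. The powers of the Hasse invariant attain these bounds.
\end{thm2}

Let us describe the proof of Theorem 1. A Newton stratum is covered by the product of an Igusa variety $\Ig$ and a purely local space. A section on $Y$ thus becomes a finite sum $\sum a_\nu\otimes e_\nu$, with $a_\nu\in\Ocal(\Ig)$ and $e_\nu$ local. We want to replace the functions $a_\nu$ by constants without creating poles along the smaller Newton strata. The right constants are a kind of leading coefficient. Say that two points of $\Ig$ over a valued field $K$ \emph{have the same degeneration} if both have good reduction and the tautological isomorphism between their $p$-divisible groups extends over $\Ocal_K$.

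\begin{thm3}
Let $S$ be as in Theorem 1 and let $V\subset\Ocal(\Ig)$ be a nonzero finite-dimensional subspace. There is a nonzero linear form $\ell\colon V\to k$ with the following property. For every valued field $K$, every $i\in\Ig(K)$ with good reduction and every $f\in V\otimes_kK$,
\[
|\ell(f)|\leq\sup_{i'}|f(i')|,
\]
where $i'$ runs over the points, with values in extensions of $K$, that have the same degeneration as $i$.
\end{thm3}

To prove Theorem 3, we parametrize degenerations by a unipotent group. Using the Igusa stack of Zhang \cite{Zha} and Daniels--van Hoften--Kim--Zhang \cite{DHKZ}, we show that the logarithm of the supremum above is subharmonic in the parameter. The form $\ell$ is then read off from its growth at infinity. The last step of the proof of Theorem 1 is a norm over a finite group, as in \cite{Kos24}.

\subsection*{Outline of the paper}
Section 2 collects the results on Shimura varieties that we use. Section 3 classifies degenerations of points of Igusa varieties. The maximum principle is proved in section 4, and Theorem 3 in section 5. In section 6 we state the main result in its precise form, derive Theorem 2 and the statements on strata, and finally give the proof.

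\section{Shimura varieties and Igusa varieties}

\subsection{Notation}
Fix a Shimura datum of Hodge-type, a reductive $\ZZ_p$-model $G$ of its group, and a level $\mathsf K=G(\ZZ_p)\mathsf K^p$ with $\mathsf K^p$ small. Let $S$ be the special fiber over $k$ of the integral canonical model \cite{Kis,KM}, and let $d=\dim S$. By Zarhin's trick, we may fix a finite map from the integral model to a Siegel scheme of principally polarized abelian varieties. Throughout the paper we make the following assumption.

\begin{assumption}\label{ass}
The boundary of the minimal compactification of the Shimura variety is empty or has dimension at most $d-2$.
\end{assumption}

A \emph{valued field} is an algebraically closed field which is complete for a nontrivial non-archimedean absolute value. Valued fields of characteristic $p$ are extensions of $k$, and embeddings are isometric. Any two valued extensions of a complete field embed in a common one. Points and neighborhoods in analytic spaces are meant in the sense of Berkovich. For an affinoid $Z$, we write $\widetilde Z$ for its canonical reduction and $\partial Z$ for its Shilov boundary. The latter is the preimage of the set of generic points of $\widetilde Z$.

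\subsection{Truncated Barsotti--Tate groups}
A \emph{crystal} over a perfect $k$-algebra $R$ is a $G$-torsor $P$ over $W(R)$ with an isomorphism $\sigma^*P[1/p]\to P[1/p]$ of relative position $\mu$. Conventions on signs and Frobenius twists will play no role.

Let $\Xcal_m$ be the fiber over $k$ of the stack $\mathrm{BT}^{G,\mu}_m$ of Gardner--Madapusi \cite{GM}. It is a smooth algebraic stack of finite type with affine diagonal. The maps $\Xcal_{m+1}\to\Xcal_m$ and $\Xcal_1\to\GZip^\mu$ are smooth and surjective. For perfect $R$, the groupoid $\Xcal_m(R)$ consists of the $m$-truncated $(G,\mu)$-displays, and $\varprojlim_m\Xcal_m(R)$ consists of the crystals. There are compatible smooth surjections $S\to\Xcal_m$, by \cite{IKY} for odd $p$ and \cite[Theorem H]{MY} in general. We write $P_x$ for the crystal of $x\in S(R)$.

The next lemma is a form of Vasiu's boundedness principle \cite{Vas}.

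\begin{lemma}\label{lem-bounded}
For each $m$ there is $m^+\geq m$ with the following property. Given two crystals over an algebraically closed field $\Omega$, every isomorphism between their truncations of level $m^+$ agrees at level $m$ with an isomorphism of crystals.
\end{lemma}

\begin{proof}
Fix $b\in G(W(k)[1/p])$. By the Dieudonn\'e--Manin theorem, the image of $\operatorname{Lie}(G)\otimes W(\Omega)$ under $\operatorname{Ad}(b)\sigma-1$ contains $p^c\operatorname{Lie}(G)\otimes W(\Omega)$, for some $c$ independent of $\Omega$. Successive approximation then shows that for large $r$ and $h\equiv1 \bmod p^{r+c}$, there is $\gamma\equiv 1\bmod p^r$ with $hb=\gamma^{-1}b\sigma(\gamma)$.

After increasing $c$, the same holds for all $g^{-1}b\sigma(g)$ with $g$ in a given bounded set. By \cite{RZ}, finitely many $b$ and one bounded set account for all crystals. Finally, up to a bounded shift of $r$, an isomorphism at level $r$ lifts to an isomorphism of torsors under which the Frobenius maps differ by some $h\equiv1\bmod p^r$. Likewise, an element $\gamma\equiv 1\bmod p^{m+1}$ is trivial at level $m$.
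\end{proof}

\subsection{Igusa varieties}\label{sec-igusa}
Let $b\in G(W(k)[1/p])$ be such that $P_b=(G,b\sigma)$ is a crystal. Let $S^b\subset S$ be its Newton stratum and $J$ the automorphism group of $P_b[1/p]$. On perfect $k$-algebras we consider two functors:
\begin{itemize}
\item the Igusa variety $\Ig$, classifying pairs $i=(x,\iota)$ with $x\in S(R)$ and $\iota\colon P_b\xrightarrow{\sim}P_x$;
\item the affine Deligne--Lusztig variety $X(b)$, classifying crystals $P$ with an isomorphism $P_b[1/p]\simeq P[1/p]$.
\end{itemize}
The first is a pro-finite \'etale cover of the perfection of a central leaf. The second is locally perfectly of finite type, with quasi-compact irreducible components \cite{HV}. We use the product formula of Oort and Mantovan in the following form.

\begin{theorem}[{\cite[\S4.3]{CS}, \cite{HK}, \cite{DHKZ}}]\label{thm-product}
The pro-\'etale $J$-torsor of isomorphisms $P_b[1/p]\simeq P_x[1/p]$ over $(S^b)^{\mathrm{perf}}$ is a product
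\[
q\colon\Ig\times X(b)\longrightarrow (S^b)^{\mathrm{perf}} .
\]
The crystal of $q(i,t)$ is the crystal of $t$. The abelian varieties at $i$ and at $q(i,t)$ are related by a quasi-isogeny which induces the given isomorphism of isocrystals.
\end{theorem}

Let $K$ be a valued field. A point $(x,\iota)\in\Ig(K)$ has \emph{good reduction} if $x\in S(\Ocal_K)$. Two such points $(x,\iota)$ and $(x',\iota')$ \emph{have the same degeneration} if $\iota'\iota^{-1}$ is defined over $W(\Ocal_K)$.

\begin{lemma}\label{lem-transport}
Let $i\in\Ig(K)$ and $t\in X(b)(K)$, and assume that $x=q(i,t)$ lies in $S(\Ocal_K)$. Then $i$ has good reduction. If $i'$ has the same degeneration as $i$, then $x'=q(i',t)$ lies in $S(\Ocal_K)$, and the isomorphism $P_x\simeq P_{x'}$ given by $t$ is defined over $W(\Ocal_K)$.
\end{lemma}

\begin{proof}
A point of $S(K)$ is integral if and only if its abelian variety has good reduction, and this property is invariant under isogeny. Quasi-isogenies extend to abelian schemes over $\Ocal_K$. Hence the isomorphism $P_x\simeq P_{x'}$ is defined over $W(\Ocal_K)[1/p]\cap W(K)=W(\Ocal_K)$.
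\end{proof}

\subsection{The Igusa stack}
We work with v-stacks on perfectoid spaces over $k$. Let $\Bun_G$ be the stack of $G_{\QQ_p}$-bundles on the Fargues--Fontaine curve. Let $\Sht$ be the stack of $G$-shtukas bounded by $\mu$ with leg at $p=0$. Its objects over $\Spa(R,R^+)$ are $G$-torsors on $\Spa W(R^+)\setminus\{[\varpi]=0\}$ with a Frobenius which is an isomorphism away from $p=0$ and has type $\mu$ along $p=0$. Let $S^\diamond$ be the sheafification of $(R,R^+)\mapsto S(R^+)$. Restricting $P_x$ defines a map $S^\diamond\to\Sht$.

Let $C$ be a valued field containing $W(k)[1/p]$. Write $\Sh^\circ_\infty$ for the good reduction locus of the Shimura variety over $C$ with infinite level at $p$, and $\pi\colon\Sh_\infty^\circ\to\Fl$ for the Hodge--Tate period map. The flag variety $\Fl$ has dimension $d$. It classifies the modifications of the trivial bundle of a fixed minuscule type, so it maps to $\Bun_G$.

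\begin{theorem}[{\cite[Theorem 1.3]{Zha} for PEL types A and C, \cite{DHKZ} in general}]\label{thm-igs}
There is a v-stack $\Igs$ over $\Bun_G$ such that
\[
S^\diamond=\Igs\times_{\Bun_G}\Sht\qquad\text{and}\qquad \Sh^\circ_\infty=\Igs\times_{\Bun_G}\Fl .
\]
The space $\Fl$ is a v-cover of an open substack of $\Bun_G$ which contains the image of $\Sht$.
\end{theorem}

Since $\pi$ is quasi-compact, so is $S^\diamond\to\Sht$.

\subsection{The minimal compactification}
Let $\Sh_r^*$ be the compactification of the Shimura variety of level $p^r$ over $C$ used in \cite[\S IV.1]{Sch}. It is projective, reduced, of pure dimension $d$, and finite over the minimal compactification of the Siegel variety.

\begin{theorem}[{\cite[Theorems III.3.18 and IV.1.1]{Sch}, \cite[\S2]{CS}}]\label{thm-scholze}
The tower $(\Sh_r^*)$ has a perfectoid limit $\Sh^*_\infty$, to which $\pi$ extends. Every point of $\Fl$ has a basis of affinoid neighborhoods $U$ such that:
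\begin{enumerate}
\item $\pi^{-1}(U)$ is affinoid perfectoid and is the preimage of an affinoid $U_r\subset\Sh^*_r$ for large $r$;
\item the ring $\varinjlim\Ocal(U_r)$ is dense in $\Ocal(\pi^{-1}(U))$.
\end{enumerate}
\end{theorem}

These properties are proved in \cite{Sch} for the standard polydiscs in the Siegel flag variety. They pass to rational subsets and to $\mathrm{GSp}_{2n}(\QQ_p)$-translates, and the interiors of these translates cover the Siegel flag variety. This gives the form stated above. We call $U$ \emph{small} if it satisfies (1) and (2) and lies in the interior of another such affinoid $U'$, which is itself contained in an open cell $\mathbb A^d\subset\Fl$.

Embed the integral minimal compactification of the Siegel scheme in a projective space $\PP$. This gives maps $g\colon \Sh^*_r\to\PP_C$. Write $\bar g(x)$ for the reduction of $g(x)$, and $\Delta$ for the special fiber of the Siegel boundary. A point $x$ has good reduction exactly when $\bar g(x)\notin\Delta$.

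\begin{lemma}\label{lem-bad}
Let $C'\supset C$ be a valued field. Let $x\in\Sh^*_\infty(C')$ be a point outside the boundary which has bad reduction. There is a $C'$-point $B$ of a $C$-variety of dimension at most $d-2$ with the following property. If $B$ is defined over a valued subfield $C\subset C''\subset C'$, then $\pi(x)$ is defined over $C''$ and $\bar g(x)$ is defined over its residue field.
\end{lemma}

\begin{proof}
Let $A$ be the abelian variety at $x$ and let $0\to T\to E\to B\to0$ be its Raynaud extension. The boundary charts of the integral toroidal compactification are compatible with the Siegel charts \cite[Theorem 4.1.5]{MP}. Hence $B$ comes from a $C'$-point of the Shimura variety attached to a proper rational boundary component. This variety has dimension at most $d-2$ by Assumption \ref{ass}.

The point $\bar g(x)$ is given by the reduction of $B$. Under $T_pE\subset T_pA$, the Hodge--Tate subspace of $A$ is the preimage of that of $B$ by the map $T_pE\otimes C'\to T_pB\otimes C'$ (see \cite[Proposition III.3.1]{Sch}). It is therefore defined over $C''$.
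\end{proof}

\section{Degenerations on Igusa varieties}

We fix $b$ as in section \ref{sec-igusa}. The parameter space constructed in this section is a concrete version of the chart $\widetilde{\mathcal M}_b$ of Fargues--Scholze \cite[\S V.3]{FS}. The relation between these charts and degenerating isocrystals is studied in \cite{GIZ}.

\subsection{Overconvergent Witt vectors}
Let $R$ be a perfectoid $k$-algebra with a power-multiplicative norm. The \emph{height} of $a=\sum p^n[a_n]\in W(R)$ is
\[
h(a)=\inf\{\tau\geq1 : |a_n|\leq\tau^{n+1}\text{ for all }n\}.
\]
One has $h(a+a')\leq\max(h(a),h(a'))$, and $h(a)=1$ if and only if $a\in W(R^\circ)$. The elements of finite height form the integral Robba ring $W^\dagger(R)$. It is the ring of germs of functions along $p=0$ on $\Spa W(R^+)\setminus\{[\varpi]=0\}$. For a valued field $K$, it is a discrete valuation ring with completion $W(K)$ \cite[\S\S4.2, 5.1]{KL}. For $x\in R$ we put
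\[
x\star a=\sum p^n[x^{n+1}a_n].
\]
If $x\in K$ and $|x|=\tau\geq1$, the elements of $W(K)$ of height at most $\tau$ are exactly those of $x\star W(\Ocal_K)$.

The following facts are well known; the first goes back to de Jong \cite[\S5]{dJ}.

\begin{lemma}\label{lem-frob}
Let $K$ be a valued field.
\begin{enumerate}
\item Let $M$ be a finite-dimensional $W^\dagger(K)[1/p]$-vector space with a $\sigma^e$-linear bijection $\Phi$. Assume that the slopes of $\Phi$ over $W(K)[1/p]$ are all $\leq0$. Then every $\Phi$-fixed vector of $M\otimes W(K)[1/p]$ lies in $M$.
\item Let $v$ be a column vector over $W^\dagger(K)$ such that $p^c\sigma(v)=Dv$, where $c\geq 0$ and $D$ is a matrix over $W(\Ocal_K)$. Then $v$ has entries in $W(\Ocal_K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) There is a $W(K)$-lattice stable under $\Phi^{-1}$, and by density it has a basis in $M$. We may assume that the fixed vector $v$ lies in this lattice. In coordinates, $\sigma^e(v)=Dv$, where the entries of $D$ lie in $W(K)$ and have height at most $\tau$ for some $\tau$. The seminorm $\lambda_n(a)=\max_{j\leq n}|a_j|\tau^{-j}$ is ultrametric and submultiplicative. Hence
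\[
\lambda_n(v)^{p^e}\leq\lambda_n(\sigma^e v)\leq\tau\lambda_n(v).
\]
It follows that $\lambda_n(v)\leq\tau$ for all $n$, so $v$ has finite height.

(2) Let $w_n$ be the maximum of $\log^+|v_j|$ over $j\leq n$ and over all entries of $v$. The equation gives $pw_n\leq w_{n+c}$. Since $w_n=O(n)$, iterating this inequality gives $w_n=0$.
\end{proof}

\subsection{A unipotent group}
Put $\theta=\operatorname{Ad}(b)\sigma$. Let $\mathfrak u=\mathfrak u_1\oplus\dots\oplus\mathfrak u_l$ be the part of positive slope of the isocrystal $(\operatorname{Lie}(G)\otimes W(k)[1/p],\theta)$, decomposed by increasing slopes. It is the Lie algebra of the unipotent radical $U_b$ of the parabolic subgroup attached to the Newton cocharacter of $b$.

Choose $\theta$-stable lattices $\nfr_j\subset\mathfrak u_j$ and put $\nfr=\bigoplus\nfr_j$. After multiplying $\nfr$ by a power of $p$, the Campbell--Hausdorff formula has integral coefficients on $\nfr$, and $\exp$ extends to a morphism from $\nfr$ to $G$ over $W(k)$. For a $p$-torsion-free $W(k)$-algebra $\Lambda$, we obtain a subgroup
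\[
\Ucal(\Lambda)=\nfr\otimes\Lambda\subset G(\Lambda).
\]
We write its group law multiplicatively, but we also use the addition of $\nfr\otimes\Lambda$ and denote the identity by $0$. Since $[\mathfrak u,\mathfrak u_j]\subset\bigoplus_{j'>j}\mathfrak u_{j'}$, we have:
\begin{equation}\label{eq-central}
\text{for $z\in\nfr_j\otimes\Lambda$, the elements $uz$, $zu$ and $u+z$ have the same first $j$ components.}
\end{equation}
Fix a basis of each $\nfr_j$. The height $h$ and the operation $\star$ extend coordinatewise to $\Ucal^\dagger(R)=\Ucal(W^\dagger(R))$.

The operator $\theta$ is $p$-adically nilpotent on $\nfr$. Hence, for any perfect ring $R$ and any $u\in\Ucal(W(R))$, the product $\gamma_u=u\,\theta(u)\,\theta^2(u)\cdots$ converges in $\Ucal(W(R))$. It is the unique solution of $u=\gamma\,\theta(\gamma)^{-1}$. In other words, $\gamma_u$ is an isomorphism of crystals $P_b\to(G,ub\sigma)$.

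\subsection{Types}

\begin{definition}
Let $u\in\Ucal^\dagger(K)$. A point $(x,\iota)$ of $\Ig$ with values in a valued field $K'\supset K$ is \emph{of type $u$} if it has good reduction and $\iota\gamma_u^{-1}$ is defined over $W^\dagger(K')$.
\end{definition}

\begin{proposition}\label{prop-type}
Every point of $\Ig(K)$ with good reduction is of type $u$ for some $u\in\Ucal^\dagger(K)$. Two points of the same type have the same degeneration.
\end{proposition}

\begin{proof}
Trivialize $P_x$ over $W(\Ocal_K)$ and write its Frobenius as $\beta\sigma$. Then $\iota$ is an element $g\in G(W(K))$ with $g^{-1}\beta\sigma(g)=b$. Put $E=W(K)[1/p]$ and $E^\dagger=W^\dagger(K)[1/p]$.

Let $M$ be an irreducible representation of $G$ over $W(k)[1/p]$. For $e$ sufficiently divisible, $(b\sigma)^e$ acts on $M$, and $M^{U_b}$ is its part of largest slope $c\in\ZZ$. So $M^{U_b}$ is spanned by vectors $v$ fixed by $p^{-c}(b\sigma)^e$. The vector $gv$ is then fixed by $p^{-c}(\beta\sigma)^e$. Lemma \ref{lem-frob}(1) gives $gM^{U_b}\subset M\otimes E^\dagger$.

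The variety $G/U_b$ is quasi-affine, so it embeds as the orbit of a $U_b$-fixed vector in a sum of such representations. Therefore $gU_b$ is an $E^\dagger$-point of $G/U_b$. As $H^1(E^\dagger,U_b)$ is trivial, we can write $g=g_0\gamma$ with $g_0\in G(E^\dagger)$ and $\gamma\in U_b(E)$. By density of $U_b(E^\dagger)$ in $U_b(E)$, we may assume that $\gamma\in\Ucal(W(K))$. Then $g_0\in G(W^\dagger(K))$, and
\[
u:=\gamma\,\theta(\gamma)^{-1}=g_0^{-1}\beta\sigma(g_0)b^{-1}
\]
lies in $\Ucal^\dagger(K)$. Since $g\gamma_u^{-1}=g_0$, the point is of type $u$.

If $(x,\iota)$ and $(x',\iota')$ are both of type $u$, then $v=\iota'\iota^{-1}$ is defined over $W^\dagger$ and satisfies $\sigma(v)=\beta'^{-1}v\beta$. Apply Lemma \ref{lem-frob}(2) to the matrices of $v$ and $v^{-1}$ in a faithful representation.
\end{proof}

Now let $\Sigma=\Spa(R,R^+)$ be affinoid perfectoid over $k$, and let $u\in\Ucal^\dagger(R)$. The pair $(G,ub\sigma)$ is defined in a neighborhood of $p=0$. By gluing Frobenius translates, it extends uniquely to a shtuka over $\Sigma$; isomorphisms extend in the same way. Put
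\[
X_u=S^\diamond\times_{\Sht}\Sigma .
\]
This v-sheaf is quasi-compact. Locally, an $(R',R'^+)$-point of $X_u$ over $\Sigma$ consists of $x\in S(R'^+)$ and an isomorphism $(G,ub\sigma)\to P_x$ over $W^\dagger(R')$. Composing with $\gamma_u$ gives a point of $\Ig(R')$. We obtain a ring homomorphism
\begin{equation}\label{eq-pullback}
\Ocal(\Ig)\longrightarrow\Ocal(X_u).
\end{equation}
By construction, the geometric points of $X_u$ above a point $\xi\in\Sigma$ are exactly the points of $\Ig$ of type $u(\xi)$.

\section{The maximum principle}

\subsection{A Hartogs-type lemma}
Let $C$ be a valued field with residue field $\widetilde C$. An \emph{approximate modulus} on a quasi-compact rigid space over $C$ is a function $\psi$ of the following form. There are a constant $c>0$, a finite affinoid cover, and analytic functions $F_i$ on its members, such that $|F_i-F_j|\leq c$ on overlaps and $\psi=\max(|F_i|,c)$ on the $i$-th member.

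\begin{lemma}\label{lem-hartogs}
Let $Z$ be a reduced affinoid of pure dimension $e$ over $C$, with a morphism $g$ to a projective space $\PP$. Let $\Delta\subset\PP_{\widetilde C}$ be closed and put $Z^\circ=\{z:\bar g(z)\notin\Delta\}$. Assume that for each $z\notin Z^\circ$, the point $(\tilde z,\bar g(z))$ of $\widetilde Z\times\PP_{\widetilde C}$ has transcendence degree at most $e-2$. Then $\partial Z\subset Z^\circ$, and every approximate modulus $\psi$ on $Z^\circ$ attains its maximum on $\partial Z$.
\end{lemma}

\begin{proof}
The first assertion is clear. Suppose first that $Z^\circ=Z$. We may assume that $\max\psi>c$, and after scaling that $\max\psi=1$. The reductions of the $F_i$ glue to a nonzero regular function on the reduced special fiber of some formal model of $Z$. This special fiber is proper over $\widetilde Z$ with connected fibers, so the function is constant on fibers. Thus $\{\psi=1\}$ is the preimage of a nonempty open subset of $\widetilde Z$, and it meets $\partial Z$.

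In general, let $z\in Z^\circ$ be such that $\tilde z$ has transcendence degree $w<e$. It suffices to find $z'\in Z^\circ$ such that $\psi(z')\geq\psi(z)$ and $\tilde z'$ has transcendence degree $>w$. Choose power-bounded functions $t_1,\dots,t_w$ on $Z$ whose reductions are algebraically independent at $\tilde z$. Choose also a point $x\in Z(C')$ above $z$, for some valued field $C'$.

Let $\mathcal B\subset\widetilde Z\times\PP_{\widetilde C}$ be the image of $Z\setminus Z^\circ$. It is the part above $\Delta$ of the special fiber of the closure of the graph of $g$. Hence it is closed, of dimension at most $e-2$. The reduction of $(t_1,\dots,t_w)(x)$ is a geometric generic point of $\mathbb A^w$, so the fiber of $\mathcal B$ above it has dimension at most $e-w-2$. The image of this fiber in $\PP$ lies in $\Delta$, which does not contain $\bar g(x)$. We can therefore choose $e-w-1$ hyperplanes through $g(x)$ whose reductions have no common point on this image.

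These hyperplanes and the conditions $t_j=t_j(x)$ give $e-1$ equations on $Z_{C'}$. Let $\Gamma$ be an irreducible component through $x$ of their zero locus. It is an affinoid of positive dimension, and it is contained in $Z^\circ_{C'}$. By the first case, there is $x'\in\partial\Gamma$ with $\psi(x')\geq\psi(x)$. The map $\widetilde\Gamma\to\widetilde Z\otimes\widetilde C'$ is finite, so the reduction of $x'$ is a non-closed point of the geometric generic fiber of $\widetilde Z\to\mathbb A^w$. The image $z'$ of $x'$ in $Z$ has the required properties.
\end{proof}

\subsection{Lifting to the flag variety}
Let $K$ be a valued field of characteristic $p$, and choose an untilt $C$ of characteristic zero. Let $\Sigma$ be the perfection of the analytic affine line over $K$, and fix a map $\Sigma\to\Sht$. We identify perfectoid spaces over $K$ with their untilts over $C$.

\begin{lemma}\label{lem-lift}
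Every point $\xi\in\Sigma$ has an affinoid neighborhood $D$ with a pro-finite \'etale cover $D_\infty\to D$ such that $D_\infty\to\Bun_G$ lifts to a $C$-morphism $\rho\colon D_\infty\to U$, for some small affinoid $U\subset\Fl$.
\end{lemma}

\begin{proof}
Consider the pointed finite \'etale covers of neighborhoods of $\xi$. Their rings of functions have a strictly henselian limit, whose image in the completed algebraic closure of $\mathcal H(\xi)$ is dense. Those with a single point above $\xi$ are cofinal.

Let $\mathcal E$ be the $G$-bundle attached to $\Sigma$. Then $\Sigma\times_{\Bun_G}\Fl$, formed over $C$, classifies minuscule modifications of $\mathcal E$ along the untilt, together with a trivialization of the modified bundle. Over a pointed cover $D_1$ on which the fiber of $\mathcal E$ at the untilt is trivial, the modifications are parametrized by the product of $D_1$ with a flag variety. The locus where the modified bundle is geometrically trivial is open and partially proper, and the trivializations form a $G(\QQ_p)$-torsor over it \cite[Theorem III.2.4]{FS}. This locus meets the fiber above $\xi$ by Theorem \ref{thm-igs}. By density, it has a section after refining $D_1$.

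We obtain a $G(\QQ_p)$-torsor $\widehat D\to D_1$ with an equivariant map $\rho\colon\widehat D\to\Fl$. Choose a point $\hat\xi$ above $\xi$, a small neighborhood $U$ of $\rho(\hat\xi)$, and a compact open subgroup $H$ such that $H\rho(\hat\xi)$ lies in the interior of $U$. The map $\widehat D/H\to D_1$ is \'etale and partially proper, so it has a section through $\hat\xi$ after refining $D_1$ again. Let $D_\infty$ be the corresponding $H$-torsor. By compactness, $\rho(D_\infty)\subset U$ after shrinking the neighborhood of $\xi$.
\end{proof}

\subsection{Subharmonicity}
Put $X=S^\diamond\times_{\Sht}\Sigma$, and write $X_D$ for the preimage of $D\subset\Sigma$. For $F\in\Ocal(X_D)$ and $\xi\in D$, let $\phi_F(\xi)$ be the supremum of $|F|$ on the fiber above $\xi$. The function $\phi_F$ is upper semicontinuous, by compactness.

The proof of the next proposition approximates $\pi$ by finite maps. A related integrality property of $\pi$ underlies the perversity theorem of Caraiani--Scholze \cite[\S6.1]{CS}.

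\begin{proposition}\label{prop-local}
Let $D$ be a rational subset of a neighborhood as in Lemma \ref{lem-lift}, and let $F\in\Ocal(X_D)$. Then $\phi_F$ attains its maximum on $\partial D$.
\end{proposition}

\begin{proof}
We restrict $D_\infty$ and $\rho$ to $D$. Put $Z_\infty=\Sh^*_\infty\times_{\Fl}D_\infty$. By Theorem \ref{thm-igs}, its good reduction locus $Z_\infty^\circ$ equals $X\times_\Sigma D_\infty$. We view $F$ as a function on $Z^\circ_\infty$.

\emph{Step 1: finite level.} The untilt of a perfected disc is the limit of discs over $C$ under $p$-th power maps. Rational subsets and finite \'etale covers descend to finite level in this tower. Hence $D_\infty$ is the limit of smooth affinoid curves $D_j$ over $C$, with finite surjective transition maps and with $\varinjlim\Ocal(D_j)$ dense in $\Ocal(D_\infty)$. Tilting preserves Shilov boundaries, by the approximation lemma, so $\varprojlim\partial D_j$ lies above $\partial D$.

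Let $U\subset U'\subset\mathbb A^d$ be as in the definition of a small affinoid. Let $\varepsilon\in C^\times$ be so small that $U$ is stable under translations of size at most $|\varepsilon|$. For large $r$ and $j$, choose maps
\[
\pi_r\colon U'_r\to\mathbb A^d,\qquad\rho_j\colon D_j\to U,\qquad\text{with}\quad |\pi_r-\pi|<|\varepsilon|,\quad|\rho_j-\rho|<|\varepsilon| .
\]
Then $\pi_r^{-1}(U)=U_r$, and this set lies in the interior of $U'_r$ in the proper variety $\Sh_r^*$. Thus $\pi_r\colon U_r\to U$ is a map of affinoids without relative boundary, so it is finite \cite[Corollary 2.5.13]{Ber}. For $\alpha=(\varepsilon,r,j)$, put
\[
Z_\alpha=\{(x,v)\in U_r\times D_j : |\pi_r(x)-\rho_j(v)|\leq|\varepsilon|\}.
\]
This is a reduced affinoid of pure dimension $d+1$, independent of the choice of $\pi_r$ and $\rho_j$. The $Z_\alpha$ form a cofiltered system with limit $Z_\infty$. The map to the product of $D_j$ with the unit polydisc
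\begin{equation}\label{eq-finite}
Z_\alpha\longrightarrow D_j\times\mathbb B^d,\qquad (x,v)\longmapsto\bigl(v,\ \varepsilon^{-1}(\pi_r(x)-\rho_j(v))\bigr)
\end{equation}
is a base change of $\pi_r$, hence finite. In particular, $\partial Z_\alpha$ lies above $\partial D_j$.

\emph{Step 2: the cusps.} We check the hypothesis of Lemma \ref{lem-hartogs} for $Z_\alpha$, with $e=d+1$. Let $z=(x,v)$ be a $C'$-point which does not have good reduction. If $x$ lies in the boundary, then $z$ lies in a closed subspace of dimension at most $d-1$, and the bound is clear.

Otherwise, lift $x$ to infinite level and let $B$ be as in Lemma \ref{lem-bad}. Let $C''\subset C'$ be the smallest valued field containing $C$ over which $(B,v)$ is defined. Since $(B,v)$ is a point of a space of dimension at most $d-1$, the residue field $\widetilde C''$ has transcendence degree at most $d-1$ over $\widetilde C$. The reduction of \eqref{eq-finite} at $z$ is unchanged if we replace $\pi_r(x)$ by $\pi(x)$. Hence this reduction and $\bar g(x)$ are both defined over $\widetilde C''$. As \eqref{eq-finite} induces a finite map on reductions, $(\tilde z,\bar g(z))$ has transcendence degree at most $d-1=e-2$.

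\emph{Step 3: passage to the limit.} Let $M=\max|F|$. We may assume that $M>0$, and we fix $0<c<M$ in $|C^\times|$. Cover $Z_\infty^\circ$ by finitely many rational subsets of $Z_\infty$ defined at finite level. On each of them, approximate $F$ within $c$ by a function $F_i$ of finite level. By quasi-compactness, the inequalities $|F_i-F_{i'}|\leq c$ already hold on the overlaps at some finite level. So $\psi=\max(|F|,c)$ comes from an approximate modulus on $Z_\alpha^\circ$ for all large $\alpha$.

By Lemma \ref{lem-hartogs}, the set of points of $Z^\circ_\alpha$ which lie above $\partial D_j$ and satisfy $\psi\geq M$ is nonempty. These sets are compact and form an inverse system. A point of their limit lies above $\partial D$ and satisfies $|F|=M$.
\end{proof}

For $s\in\RR$, let $\xi_s\in\Sigma$ be the Gauss point of radius $e^s$.

\begin{theorem}\label{thm-max}
Assume that $|K^\times|=\RR_{>0}$ and let $F\in\Ocal(X)$. The function $s\mapsto\log\phi_F(\xi_s)$, with values in $[-\infty,\infty)$, is convex. Moreover, $\phi_F(x)\leq\phi_F(\xi_s)$ for all $x\in K$ with $|x|\leq e^s$.
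\end{theorem}

\begin{proof}
A harmonic function on a rational subset $D$ of the line is a uniform limit of functions $\frac1N\log|a|$ with $a\in\Ocal(D)^\times$. Apply Proposition \ref{prop-local} to the functions $F^Na^{-1}$. We see that for $D$ as in that proposition, a harmonic function which dominates $\log\phi_F$ on $\partial D$ dominates it on $D$.

Thus $\max(\log\phi_F,c)$ is locally subharmonic for each $c\in\RR$. Subharmonicity is a local property \cite[\S3.1]{Thu}, so the same domination holds on every affinoid. The two assertions are the cases of an annulus and of a disc, after letting $c\to-\infty$.
\end{proof}

\section{Leading coefficients}

\subsection{Gauges}
Fix a nonzero finite-dimensional subspace $V\subset\Ocal(\Ig)$. For a valued field $K$, we also write $\xi_s$ for the coordinate of the Gauss point of radius $e^s$, viewed as an element of a valued extension of $K$.

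\begin{definition}
A \emph{gauge} is a family of ultrametric seminorms $N_u$ on $V\otimes K$, indexed by the valued fields $K$ of characteristic $p$ and the elements $u\in\Ucal^\dagger(K)$, with the following properties.
\begin{enumerate}
\item[(G1)] It is compatible with extensions of $K$. Replacing the absolute value by its $t$-th power, for $t>0$, replaces $N_u$ by $N_u^t$.
\item[(G2)] One has $N_{\gamma^{-1}u\theta(\gamma)}=N_u$ for all $\gamma\in\Ucal(W(\Ocal_K))$.
\item[(G3)] The seminorm $N_0$ is nonzero on $V$. There is $c\geq0$ such that $N_u(a)\leq h(u)^c$ for all $u$ and all $a\in V$.
\item[(G4)] For $u,u'\in\Ucal^\dagger(K)$ and $f\in V\otimes K$, the function $s\mapsto\log N_{u+\xi_s\star u'}(f)$ is convex on $\RR$. Its value at $s$ is at least $\log N_{u+x\star u'}(f)$ for all $x\in K$ with $|x|\leq e^s$.
\end{enumerate}
\end{definition}

Taking $\gamma=\gamma_u$ in (G2), we see that $N_u=N_0$ whenever $h(u)=1$.

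\begin{proposition}\label{prop-gauge}
The seminorms $\|f\|_u=\sup\{|f(i)| : i\text{ is of type }u\}$ form a gauge.
\end{proposition}

\begin{proof}
Property (G1) is clear. Property (G2) follows from $\gamma_{\gamma^{-1}u\theta(\gamma)}=\gamma^{-1}\gamma_u$. For (G4), we may enlarge $K$ so that $|K^\times|=\RR_{>0}$. If $x$ is the coordinate on the perfected affine line $\Sigma$, then $u+x\star u'$ has finite height on each disc, so it defines a map $\Sigma\to\Sht$. Apply Theorem \ref{thm-max} to the image of $f$ under \eqref{eq-pullback}.

We turn to (G3). The points of $\Ig(k)$ are of type $0$ and are dense in the reduced scheme $\Ig$. Hence $\|\cdot\|_0$ is nonzero on $V$.

Next, fix $a\in V$. We claim that $\|a\|_u$ is bounded on the pairs $(K,u)$ with $h(u)\leq 2$. Let $(K_j,u_j)$ be a sequence of such pairs. We may assume that all $K_j$ contain a common valued field. The ring $R$ of bounded sequences in $\prod K_j$ is then perfectoid, and $u=(u_j)$ lies in $\Ucal^\dagger(R)$. The function $a$ is bounded on the quasi-compact space $X_u$, which proves the claim.

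Applying the claim to a basis of $V$, we find $c\geq 0$ such that $\|a\|_u\leq2^c$ for all $a\in V$ and $h(u)\leq 2$. Rescaling the absolute value gives $\|a\|_u\leq\tau^c$ for every $\tau>h(u)$.
\end{proof}

\subsection{Eliminating the parameter}

\begin{proposition}\label{prop-step}
Let $N$ be a gauge such that $N_u$ depends only on the first $j$ components of $u$, where $j\geq1$. There is a gauge $N'\leq N$ such that $N'_u$ depends only on the first $j-1$ components of $u$.
\end{proposition}

\begin{proof}
For $s\geq0$, put
\[
N^{(s)}_u(f)=\sup\{N_{u+z}(f) : K'\supset K,\ z\in\nfr_j\otimes W^\dagger(K'),\ h(z)\leq e^s\}.
\]
This is finite by (G3) and compatible with extensions of $K$. Raising the absolute value to the power $t$ replaces the index $s$ by $ts$ and raises the seminorm to the power $t$. We prove four assertions.

(a) \emph{One has $N^{(0)}=N$, and each $N^{(s)}$ satisfies} (G2). If $z\in\nfr_j\otimes W(\Ocal_{K'})$, then $\gamma=-\sum_{n\geq0}\theta^n(z)$ lies in the same lattice and satisfies $\theta(\gamma)-\gamma=z$. By \eqref{eq-central}, the elements $u+z$ and $\gamma^{-1}u\theta(\gamma)$ have the same first $j$ components. Hence $N_{u+z}=N_u$. Similarly, for arbitrary $\gamma$ and $z\in\nfr_j\otimes W^\dagger(K')$, the elements $\gamma^{-1}(u+z)\theta(\gamma)$ and $\gamma^{-1}u\theta(\gamma)+z$ have the same first $j$ components. This gives (G2).

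(b) \emph{Each $N^{(s)}$ satisfies} (G4). By the second part of (G4) for $N$,
\[
N^{(s)}_{u+\xi_t\star u'}(f)=\sup_{K',z}N_{u+z+\xi'_t\star u'}(f),
\]
where $z$ runs over the same set as above and $\xi'_t$ is the Gauss point over $K'$. Both parts of (G4) pass to this supremum.

(c) \emph{The function $s\mapsto\log N^{(s)}_u(f)$ is convex.} After enlarging $K'$, every $z$ of height at most $e^s$ has the form $x\star z_0$ with $|x|=e^s$ and $h(z_0)=1$. By (G4), we get
\[
N_u^{(s)}(f)=\sup\{N_{u+\xi'_s\star z_0}(f) : K'\supset K,\ z_0\in\nfr_j\otimes W(\Ocal_{K'})\},
\]
and the logarithm of each term is convex in $s$.

By (c) and (G3), the limit $\delta(u,f)=\lim_{s\to\infty}\frac1s\log N^{(s)}_u(f)$ exists in $[-\infty,c]$. Put
\[
\delta_0=\max_{a\in V}\log N_0^{(1)}(a).
\]
The maximum is attained on any basis of $V$. For $a\in V$, rescaling shows that $N_0(a)\in\{0,1\}$ and that $N_0^{(s)}(a)=N_0^{(1)}(a)^s$ for $s>0$. Hence $\delta_0\geq0$, and $\delta(0,f)\leq\delta_0$ for all $f$.

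(d) \emph{One has $\delta(u,f)\leq\delta_0$ for all $u$ and $f$.} By (b), the function $t\mapsto\delta(\xi_t\star u,f)$ is a pointwise limit of convex functions on $\RR$. It is convex and bounded above, hence constant. For $t$ very negative we have $h(\xi_t\star u)=1$, so by (a) this constant is $\delta(0,f)$. Since $u=1\star u$, assertion (b) also gives
\[
\delta(u,f)\leq\delta(\xi_0\star u,f)=\delta(0,f)\leq\delta_0 .
\]

By (c) and (d), the quantity $e^{-s\delta_0}N_u^{(s)}(f)$ is non-increasing in $s$. Define
\[
N'_u(f)=\lim_{s\to\infty}e^{-s\delta_0}N^{(s)}_u(f).
\]
Then $N'\leq N^{(0)}=N$. The family $N'$ consists of ultrametric seminorms and satisfies (G1), (G2) and (G4). If $a\in V$ attains the maximum $\delta_0$, then $N'_0(a)=1$, so (G3) holds as well. Finally, for $z\in\nfr_j\otimes W^\dagger(K)$ we have $N^{(s)}_{u+z}=N_u^{(s)}$ as soon as $e^s\geq h(z)$. Thus $N'_u$ does not depend on the $j$-th component of $u$.
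\end{proof}

\subsection{Proof of Theorem 3}
Apply Proposition \ref{prop-step} to the gauge of Proposition \ref{prop-gauge} for $j=l,l-1,\dots,1$. We obtain a gauge $N$, independent of $u$, such that $N\leq\|\cdot\|_u$ for all $u$. On $V$ it takes only the values $0$ and $1$. Its kernel $V_0\subset V$ is a proper subspace. Let $a_1,\dots,a_r\in V$ lift a basis of $V/V_0$. We claim that
\begin{equation}\label{eq-gauss}
N\Bigl(\sum c_\nu a_\nu\Bigr)=\max_\nu|c_\nu|\qquad\text{for all $K$ and all $c_\nu\in K$.}
\end{equation}

Suppose not. Then there is a nonzero sum $f=\sum c_\nu a_\nu$ with $N(f)<1$ whose nonzero coefficients all have absolute value $1$. Choose such a sum, over any $K$, with as few terms as possible, and normalize one coefficient to be $1$.

If all the residues $\tilde c_\nu$ lie in $k$, then $\sum\tilde c_\nu a_\nu$ is an element of $V\setminus V_0$ of seminorm $<1$, which is impossible. So some $\tilde c_\nu$ is transcendental over $k$. The field $k(c_\nu)$ is then trivially valued, and $c_\nu\mapsto c_\nu+1$ is an isometric automorphism of it. Hence there are two $k$-embeddings $\alpha,\beta$ of $K$ into a valued field with $\alpha(c_\nu)=\beta(c_\nu)+1$. After discarding its coefficients of absolute value $<1$, the difference $\alpha(f)-\beta(f)$ is a shorter sum of the same kind. This contradiction proves \eqref{eq-gauss}.

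Let $\ell$ be any nonzero linear form on $V/V_0$. By \eqref{eq-gauss}, we have $|\ell(f)|\leq N(f)\leq\|f\|_u$ for all $u$ and $f$. Theorem 3 now follows from Proposition \ref{prop-type}.\qed

\section{Main result}

\subsection{The cone theorem}
Let $\Ycal\to\Xcal_m$ be schematic and of finite type, and define $Y$ and $\Ycal_r$ as in the introduction. With the notation of Lemma \ref{lem-bounded}, put $m'=(m^+)^+$. Since $Y\to\Ycal_{m'}$ is smooth and surjective, pullback of sections is injective. Theorem 1 is therefore contained in the following statement.

\begin{theorem}\label{thm-main}
Assume that $\Ycal$ is normal. Let $\Lcal$ be a line bundle on $\Ycal$ and let $f\in H^0(Y,\Lcal)$ be nonzero. There are $N\geq1$ and a nonzero section $s\in H^0(\Ycal_{m'},\Lcal^N)$ with the following properties.
\begin{enumerate}
\item Let $\Ical\subset\Ocal_Y$ be the pullback of a coherent ideal on some $\Ycal_r$. If $f$ is a section of $\Ical\Lcal$, then on $Y$ the section $s$ lies in $\overline{\Ical^N}\Lcal^N$, where the bar denotes integral closure.
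\item Assume that $(\Ycal,\Lcal)$ is pulled back from a stack $\Ycal_{\zip}$ over $\GZip^\mu$ whose $\mu$-ordinary locus is dense. Then $s$ descends to $\Ycal_{\zip}$.
\end{enumerate}
\end{theorem}

\subsection{Strata}
The stack $\GF^\mu$ of \cite{GK19} is a flag bundle over $\GZip^\mu$. It carries line bundles $\Lcal(\lambda)$ whose direct images are the bundles $\Vcal_I(\lambda)$. Its closed strata $\overline{\Fcal}_w$ are indexed by the Weyl group. They are smoothly equivalent to Schubert varieties, hence normal.

Let $\Ccal_{S,w}$ be the set of $\lambda$ such that $\Lcal(N\lambda)$ has a nonzero section on the pullback of $\overline{\Fcal}_w$ to $S$ for some $N\geq1$. Define $\Ccal_{r,w}$ and $\Ccal_{\zip,w}$ in the same way, with $\Xcal_r$ and $\GZip^\mu$ in place of $S$.

\begin{corollary}\label{cor-strata}
There is an integer $r$, depending only on $(G,\mu)$, such that:
\begin{enumerate}
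\item One has $\Ccal_{S,w}=\Ccal_{r,w}$ for every $w$.
\item If $\overline{\Fcal}_w$ dominates $\GZip^\mu$, then $\Ccal_{S,w}=\Ccal_{\zip,w}$.
\item Let $Z$ be the normalized closure of an Ekedahl--Oort stratum, a Newton stratum or a central leaf. Then $Z$ is pulled back from a stack $\mathcal Z$ over $\Xcal_r$. For every $\lambda$, one has $H^0(Z,\Vcal_I(N\lambda))\neq0$ for some $N\geq1$ if and only if $H^0(\mathcal Z,\Vcal_I(N\lambda))\neq0$ for some $N\geq1$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first two assertions are special cases of Theorem \ref{thm-main}. By Lemma \ref{lem-bounded}, all the strata in (3) come from $\Xcal_{1^+}$. Closure and normalization commute with smooth base change. It remains to apply Theorem \ref{thm-main} to the flag bundle over the normalized closure.
\end{proof}

On a leaf, the criterion becomes explicit.

\begin{corollary}
Let $\Ycal$ be normal, with a dense open substack $\Ycal^\circ$ whose preimage in $Y$ maps isomorphically onto a central leaf. Let $D$ be a Cartier divisor on $\Ycal$ supported outside $\Ycal^\circ$. Then $H^0(Y,\Ocal(D))\neq0$ if and only if $D\geq0$.
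\end{corollary}

\begin{proof}
The stack $\Ycal^\circ_{m'}$ is reduced and has a single point. A nonzero section of $\Ocal(ND)$ on $\Ycal_{m'}$ is therefore a nonzero constant function, and this forces $D\geq0$. The converse is clear.
\end{proof}

\subsection{Orders of vanishing}
We prove Theorem 2. Let $Z$ be a central leaf with $a$-number $a$, and assume that $f$ has order at least $e$ at every point of $Z$. Let $\Ical$ be the ideal of functions of order at least $e$ at the generic points of $Z$. It is pulled back from some $\Xcal_r$. Theorem \ref{thm-main}, applied to $\Ycal=\Xcal_1$, gives a nonzero section $s$ of $\omega^{N\kappa}$ on $\Xcal_{m'}$ whose order along $Z$ is at least $Ne$. The ordinary locus of $\Xcal_{m'}$ is dense and consists of a single point. Hence $s^{p-1}$ is a nonzero constant multiple of $\Ha^{N\kappa}$, where $\Ha$ is the Hasse invariant.

It is well known that $\Ha$ has order exactly $a$ at each point of $Z$. Indeed, the Hodge and conjugate filtrations meet in a subspace of dimension $a$. By the Kodaira--Spencer isomorphism, the leading term of $\Ha$ is the determinant of the universal symmetric bilinear form on this subspace. We conclude that $(p-1)e\leq a\kappa$, with equality possible for the powers of $\Ha$.\qed

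\subsection{Proof of the cone theorem}
\emph{Step 1: reduction to one Newton stratum.} We may assume that all generic points of $Y$ lie in the same Newton stratum. In case (2) this is automatic. Otherwise, replace $m$ by $m^+$, and $\Ycal$ by a connected component of the normal stack $\Ycal_{m^+}$ above which $f$ is nonzero. All generic points of $Y$ then map to the generic point of $\Ycal$, so they have the same Newton class by Lemma \ref{lem-bounded}. A section on this component extends by zero to the others. It now suffices to construct $s$ on $\Ycal_{m^+}$, for the new value of $m$.

Let $b$ represent the generic Newton class. The Newton stratum $Y^b$ is open and dense in $Y$. Let $T$ be the perfection of $X(b)\times_{\Xcal_m}\Ycal$. By Theorem \ref{thm-product}, there is a $J$-torsor
\[
q\colon\Ig\times T\longrightarrow(Y^b)^{\mathrm{perf}},
\]
and $q^*\Lcal$ is the pullback of a $J$-equivariant line bundle on $T$, again denoted by $\Lcal$.

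\emph{Step 2: construction of $s$.} Remove from each irreducible component of $T$ its intersection with the other components. We obtain disjoint quasi-compact open subsets, which are permuted by $J$ and have dense union. Choose one of them, $T^0$, such that $q^*f$ is nonzero on $\Ig\times T^0$. On this product we can write
\[
q^*f=\sum_\nu a_\nu\otimes e_\nu\ \in\ \Ocal(\Ig)\otimes_kH^0(T^0,\Lcal),
\]
where both families $(a_\nu)$ and $(e_\nu)$ are finite and linearly independent. Apply Theorem 3 to the span of the $a_\nu$, and put
\[
v=\sum_\nu\ell(a_\nu)e_\nu\ \in H^0(T^0,\Lcal).
\]
This section is nonzero.

The image of $T^0$ in the affine Grassmannian is bounded. Hence an open subgroup of $J$ fixes the lattices in this image and acts trivially on their truncations of level $m$. It therefore acts trivially on $(T^0,\Lcal)$. By boundedness again, the stabilizer $J^0$ of $T^0$ is compact. So $J^0$ acts on $(T^0,\Lcal)$ through a finite group $\Gamma$. The section
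\[
\prod_{\gamma\in\Gamma}\gamma^*v
\]
is $J^0$-invariant, and it is nonzero because $T^0$ is integral.

The set $Y^0=q(\Ig\times T^0)$ is open in $Y$, and $\Ig\times T^0$ is a $J^0$-torsor over its perfection. Thus the product above descends to $(Y^0)^{\mathrm{perf}}$. After raising it to a power of $p$, we obtain a nonzero section $s\in H^0(Y^0,\Lcal^N)$. We set $s=0$ on the components of $Y$ which do not meet $Y^0$.

\emph{Step 3: regularity.} Let $\Ical$ be as in (1), with $f$ a section of $\Ical\Lcal$; the case $\Ical=\Ocal_Y$ is allowed. Let $K$ be a valued field and let $y\in Y(\Ocal_K)$ have its generic point in $Y^0$. The lattice $y^*\Lcal$ defines a norm on the generic fiber of $y^*\Lcal$. Write $|\Ical(y)|$ for the absolute value of a generator of the ideal of $\Ocal_K$ generated by $\Ical$.

Let $(i,t)\in\Ig(K)\times T^0(K)$ be any point above $y$. By Lemma \ref{lem-transport}, $i$ has good reduction. Let $i'\in\Ig(K')$ have the same degeneration as $i$. By the same lemma, the images in $S$ of $q(i,t)$ and $q(i',t)$ are integral points, and their crystals are identified over $\Ocal_{K'}$. Since $Y=\Ycal\times_{\Xcal_m}S$, it follows that $q(i',t)$ extends to a point $y'\in Y(\Ocal_{K'})$ which has the same image as $y$ in $\Ycal_r(\Ocal_{K'})$ for every $r$. Therefore
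\[
|f(i',t)|\leq|\Ical(y')|=|\Ical(y)| .
\]
Trivialize $y^*\Lcal$ and apply Theorem 3 to $\sum a_\nu\otimes e_\nu(t)$. This gives $|v(t)|\leq|\Ical(y)|$. The same bound holds for all $J^0$-translates of $(i,t)$, so
\[
|s(y)|\leq|\Ical(y)|^N .
\]
First take $\Ical=\Ocal_Y$ and let $y$ run over the valuations of the prime divisors of $Y$. Since $Y$ is normal, $s$ extends to a section of $\Lcal^N$ on $Y$. For general $\Ical$, the valuative criterion for integral dependence gives (1).

\emph{Step 4: descent.} Let $y,y'$ be geometric points of $Y$, with an isomorphism between their images in $\Ycal_{m^+}$. By Lemma \ref{lem-bounded}, the induced isomorphism in $\Ycal$ comes from an isomorphism of their crystals. Suppose that $y=q(i,t)$ with $t\in T^0$. Transporting the trivialization of the isocrystal from $y$ to $y'$, we get $y'=q(i',t)$ for some $i'$. Hence $y'\in Y^0$ and $s(y')=s(y)$.

The scheme $Y\times_{\Ycal_{m^+}}Y$ is smooth over $Y$ via both projections. It is thus reduced, and its generic points map to generic points of $Y$. By the previous paragraph, the two pullbacks of $s$ agree at each of its generic points, so they are equal. Therefore $s$ descends to $\Ycal_{m^+}$.

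Finally, assume that we are in case (2). All geometric points of the $\mu$-ordinary locus have isomorphic crystals \cite{Wor}. Let $L_0\subset G$ be the centralizer of the Galois conjugates of a dominant representative of $\mu$. Over an algebraically closed field, the automorphism group of the $\mu$-ordinary zip is $L_0(\FF_p)$ \cite{KW}, and that of the $\mu$-ordinary crystal contains $L_0(\ZZ_p)$. Since $L_0$ is smooth, every isomorphism of $\mu$-ordinary zips lifts to an isomorphism of crystals. The argument above then applies to $Y\times_{\Ycal_{\zip}}Y$ and shows that $s$ descends to $\Ycal_{\zip}$. This completes the proof of Theorem \ref{thm-main}.\qed

\begin{thebibliography}{DHKZ}
\bibitem[Ber]{Ber} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.
\bibitem[CS]{CS} A. Caraiani, P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).
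\bibitem[DHKZ]{DHKZ} P. Daniels, P. van Hoften, D. Kim, M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, arXiv:2408.01348.
\bibitem[dJ]{dJ} A. J. de Jong, \emph{Homomorphisms of Barsotti--Tate groups and crystals in positive characteristic}, Invent. Math. 134 (1998).
\bibitem[DK17]{DK17} F. Diamond, P. Kassaei, \emph{Minimal weights of Hilbert modular forms in characteristic $p$}, Compos. Math. 153 (2017).
\bibitem[DK25]{DK25} F. Diamond, P. Kassaei, \emph{Cones of weights and minimal cones of the Goren--Oort strata in Hilbert modular varieties}, arXiv:2505.17523.
\bibitem[FS]{FS} L. Fargues, P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[GM]{GM} Z. Gardner, K. Madapusi, \emph{An algebraicity conjecture of Drinfeld and the moduli of $p$-divisible groups}, arXiv:2412.10226.
\bibitem[GIZ]{GIZ} I. Gleason, A. Ivanov, F. Zillinger, \emph{Meromorphic vector bundles on the Fargues--Fontaine curve}, arXiv:2307.00887.
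\bibitem[GK18]{GK18} W. Goldring, J.-S. Koskivirta, \emph{Automorphic vector bundles with global sections on $G$-Zip$^{\mathcal Z}$-schemes}, Compos. Math. 154 (2018).
\bibitem[GK19]{GK19} W. Goldring, J.-S. Koskivirta, \emph{Strata Hasse invariants, Hecke algebras and Galois representations}, Invent. Math. 217 (2019).
\bibitem[GK22]{GK22} W. Goldring, J.-S. Koskivirta, \emph{Divisibility of mod $p$ automorphic forms and the cone conjecture for certain Shimura varieties of Hodge-type}, arXiv:2211.16817.
\bibitem[HK]{HK} P. Hamacher, W. Kim, \emph{$l$-adic \'etale cohomology of Shimura varieties of Hodge type with non-trivial coefficients}, Math. Ann. 375 (2019).
\bibitem[HV]{HV} P. Hamacher, E. Viehmann, \emph{Finiteness properties of affine Deligne--Lusztig varieties}, Doc. Math. 25 (2020).
\bibitem[IKY]{IKY} N. Imai, H. Kato, A. Youcis, \emph{The prismatic realization functor for Shimura varieties of abelian type}, arXiv:2310.08472.
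\bibitem[KL]{KL} K. Kedlaya, R. Liu, \emph{Relative $p$-adic Hodge theory: foundations}, Ast\'erisque 371 (2015).
\bibitem[KM]{KM} W. Kim, K. Madapusi Pera, \emph{2-adic integral canonical models}, Forum Math. Sigma 4 (2016).
\bibitem[Kis]{Kis} M. Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[Kos23]{Kos23} J.-S. Koskivirta, \emph{Cohomology vanishing for Ekedahl--Oort strata on Hilbert--Blumenthal Shimura varieties}, arXiv:2311.18562.
\bibitem[Kos24]{Kos24} J.-S. Koskivirta, \emph{The cone conjecture for vector-valued Siegel automorphic forms}, arXiv:2403.16093.
\bibitem[KW]{KW} J.-S. Koskivirta, T. Wedhorn, \emph{Generalized $\mu$-ordinary Hasse invariants}, J. Algebra 502 (2018).
\bibitem[MP]{MP} K. Madapusi Pera, \emph{Toroidal compactifications of integral models of Shimura varieties of Hodge type}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).
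\bibitem[MY]{MY} K. Madapusi, A. Youcis, \emph{On canonicity for integral models of Shimura varieties with hyperspecial level}, arXiv:2604.06442.
\bibitem[RZ]{RZ} M. Rapoport, T. Zink, \emph{A finiteness theorem in the Bruhat--Tits building: an application of Landvogt's embedding theorem}, Indag. Math. 10 (1999).
\bibitem[Sch]{Sch} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).
\bibitem[Thu]{Thu} A. Thuillier, \emph{Th\'eorie du potentiel sur les courbes en g\'eom\'etrie analytique non archim\'edienne}, thesis, Rennes, 2005.
\bibitem[Vas]{Vas} A. Vasiu, \emph{Crystalline boundedness principle}, Ann. Sci. \'Ec. Norm. Sup\'er. 39 (2006).
\bibitem[Wor]{Wor} D. Wortmann, \emph{The $\mu$-ordinary locus for Shimura varieties of Hodge type}, arXiv:1310.6444.
\bibitem[Zha]{Zha} M. Zhang, \emph{A PEL-type Igusa stack and the $p$-adic geometry of Shimura varieties}, arXiv:2309.05152.
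\end{thebibliography}

\end{document}
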